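\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=30truemm,right=30truemm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
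\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ord}{ord}

\title[The DK conjecture for three-dimensional orbifolds]{Equivariant modifying sheaves and\\ the DK conjecture for three-dimensional orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,B)$ and $(Y,C)$ be three-dimensional pairs of quotient type. We prove that if the pairs are $K$-equivalent, then the associated orbifolds are derived equivalent. This is the three-dimensional case of a conjecture of Kawamata. We also prove that a $K$-inequality $(X,B)\geq_K(Y,C)$ induces a fully faithful functor if $K_Y+C$ is nef over a common base. Both proofs take place on canonical covers, and the second one carries equivariant modifying sheaves backwards through a log minimal model program. As applications, we obtain a derived McKay correspondence for all crepant orbifold models and all minimal models of $\C^3/G$, where $G\subset\mathrm{GL}_3(\C)$ is any finite subgroup.
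\end{abstract}

\maketitle

\section{Introduction}

Bondal--Orlov and Kawamata predicted that derived categories of birational varieties are ordered in the same way as their canonical divisors \cite{BO95, BO02, Kaw02b}. For smooth projective threefolds, $K$-equivalence implies derived equivalence \cite{Bri, Kaw02b}, and flops of terminal threefolds have been treated in \cite{Che, Kaw02b, VdB04, AC}. Kawamata then proposed a logarithmic version, which allows stabilizers in every codimension and contains the derived McKay correspondence.

\begin{dfn}[{\cite{Kaw05, Kaw18b}}] Let $X$ be a normal variety with a $\Q$-divisor $B$.
\begin{itemize}
\item[(1)] $(X,B)$ is {\it of quotient type} if $X$ is the coarse space of a smooth separated Deligne--Mumford stack $\wt X$ with trivial generic stabilizer, and $K_X+B$ pulls back to $K_{\wt X}$. The stack $\wt X$ is determined by the pair, and we call it the {\it orbifold} of $(X,B)$.
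\item[(2)] We write $(X,B)\geq_K(Y,C)$ if $p^*(K_X+B)\geq q^*(K_Y+C)$ for some projective birational morphisms $p\colon W\to X$ and $q\colon W\to Y$. If equality holds, the pairs are {\it $K$-equivalent}.
\end{itemize}
\end{dfn}

\begin{conj}[{\cite{Kaw05}, \cite[Section 4]{Kaw18b}}]\label{conj}
Let $(X,B)$ and $(Y,C)$ be projective pairs of quotient type.
\begin{itemize}
\item[(1)] If they are $K$-equivalent, then $\Db(\wt X)\cong\Db(\wt Y)$.
\item[(2)] If $(X,B)\geq_K(Y,C)$, there is a fully faithful functor $\Db(\wt Y)\to\Db(\wt X)$.
\end{itemize}
\end{conj}

Kawamata proved the conjecture for toric and toroidal flips and divisorial contractions, and proved (1) for toric pairs \cite{Kaw02a, Kaw05, Kaw16}. In dimension three, (1) is known when $B=C=0$ and the singularities are terminal \cite{Kaw02b} or Gorenstein \cite{BKR, CT}. For $G\subset \mathrm{GL}_3(\C)$, Kawamata embedded the derived category of one particular terminal model of $\C^3/G$ into $\Db([\C^3/G])$, and described the complement \cite{Kaw18a}. Recently, Zhang--Zhang showed that (2) is false in every dimension at least three \cite{ZZ}. Thus (2) needs an additional hypothesis.

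This paper proves (1) in dimension three, and proves (2) in dimension three when the smaller pair is relatively minimal. We use the method of Dao--Iyama--Takahashi--Wemyss \cite{DITW} and Hirano \cite{Hir}, who study modifying modules over a $\Q$-Gorenstein ring through equivariant modules over its canonical cover.

\subsection{$K$-equivalent orbifolds}

We fix a quasi-projective variety $S$, which may be a point. All threefolds below are projective over $S$, and all birational maps are defined over $S$.

\begin{thm}\label{intro 1}
Let $(X,B)$ and $(Y,C)$ be three-dimensional pairs of quotient type. If they are $K$-equivalent, then $\Db(\wt X)\cong\Db(\wt Y)$.
\end{thm}

There is no assumption on the stabilizers or on the positivity of $K_X+B$, and the birational map may both contract and extract divisors. The proof regards $\wt X$ as an equivariant crepant resolution of the canonical cover of $(X,B)$. The main observation is that the crepant divisors over this cover come precisely from the divisors over $X$ whose log discrepancy has the form $1/m$. Once these are extracted, the two orbifolds are related by equivariant flops of smooth threefolds.

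\subsection{Minimal orbifolds}

Let $(X,B)$ be a klt pair whose coefficients have the form $1-1/m$. Its local canonical covers glue to a Gorenstein stack $\pi\colon\cX\to X$. We say that the pair is {\it cover terminal} if $\cX$ has terminal singularities. This is weaker than terminality of the pair: for example, it holds for $\C^3/\frac1n(1,1,1)$ whenever $3\nmid n$.

\begin{thm}\label{intro 2}
Let $(X,B)$ be a three-dimensional pair of quotient type. Assume that $(X,B)\geq_K(Y,C)$ and that $K_Y+C$ is nef over $S$.
\begin{itemize}
\item[$(1)$] If $(Y,C)$ is of quotient type, there is a fully faithful functor $\Db(\wt Y)\to\Db(\wt X)$.
\item[$(2)$] If $(Y,C)$ is $\Q$-factorial and cover terminal, there is a fully faithful functor $\Perf\cY\to\Db(\wt X)$.
\end{itemize}
\end{thm}

Taking for $S$ the base of a contraction, we see that Conjecture \ref{conj}\,(2) holds for every log flip and every log divisorial contraction between three-dimensional pairs of quotient type. By \cite{ZZ}, the nefness assumption cannot be removed.

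A log minimal model program leaves the class of pairs of quotient type, and it can create new crepant divisors over the canonical covers. We deal with the second problem by extracting all such divisors in advance. For the first problem, we attach to each intermediate pair a family of modification algebras $\cA_N=\pi_*\sEnd(N)$, where $N$ is a {\it modifying generator} on $\cX$ (Definition \ref{dfn mg}).

\begin{thm}\label{intro 3}
Let $(X,B)\dashrightarrow(Y,C)$ be a log divisorial contraction, a log flip or a log flop between three-dimensional $\Q$-factorial cover terminal pairs. For every modifying generator $N'$ on $\cY$, there are a modifying generator $N$ on $\cX$ and a fully faithful functor $\Perf\cA_{N'}\to\Perf\cA_N$.
\end{thm}

If $\cX$ is smooth, then $\Perf\cA_N\cong\Db(\cX)$ for every $N$. Hence the auxiliary algebras disappear from the final statement.

The proof of Theorem \ref{intro 3} rests on a global version of the two-term resolutions in \cite[Lemma 6.9, Theorem 6.10]{Hir}, which go back to Iyama--Reiten and Iyama--Wemyss \cite{IR, IW}. We also use universal extensions as in \cite{VdB04}, and elementary modifications along a divisor as in \cite{Lan, CS}. The use of a $G$-Hilbert scheme for the unimodular part of a group, followed by toric modifications, is taken from \cite{IU, Kaw18a}.

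\subsection{Applications to the McKay correspondence}

\begin{cor}\label{intro cor 1}
Let $G\subset\mathrm{GL}_3(\C)$ be a finite subgroup, and let $(X,B)$ be the pair whose orbifold is $[\C^3/G]$. Let $Y\to X$ be a projective birational morphism.
\begin{itemize}
\item[$(1)$] If $(Y,C)$ is of quotient type and crepant over $(X,B)$, then $\Db(\wt Y)\cong\Db([\C^3/G])$.
\item[$(2)$] If $Y$ is $\Q$-factorial and terminal, and $K_Y$ is nef over $X$, then there is a fully faithful functor $\Perf\cY\to\Db([\C^3/G])$.
\end{itemize}
\end{cor}

The following embedding was predicted in \cite[Section 5]{BO02}.

\begin{cor}\label{intro cor 2}
Let $Y$ be a quasi-projective threefold with canonical quotient singularities, and let $\wt Y$ be the orbifold of $(Y,0)$. For every projective resolution $X\to Y$, there is a fully faithful functor $\Db(\wt Y)\to\Db(X)$. If the resolution is crepant, the two categories are equivalent.
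\end{cor}

We do not describe the orthogonal complements of these embeddings, and our arguments do not apply in dimension four or higher.

\subsection{Notation}

We work over $\C$. From now on, a {\it pair} is a three-dimensional klt pair $(X,B)$, projective over $S$, whose coefficients belong to $\{1-1/m\mid m\in\Z_{>0}\}$. We often denote it by $X$, and put $D_X=K_X+B$. A {\it divisor over $X$} is a prime divisor $E$ on $X$ or on a higher model, and $a_X(E)$ is its log discrepancy. Thus $X\geq_KY$ means that $a_X(E)\leq a_Y(E)$ for all $E$. We use the existence and termination of log flips in dimension three \cite{KM, Kaw92, Sho}.

We write $\Db$ for the bounded derived category of coherent sheaves. For a coherent algebra $\cA$, we write $\Perf\cA$ for the category of perfect complexes of right $\cA$-modules. All functors between these categories are exact. We put $F^*=\sHom(F,\cO)$ and $F^\vee=R\sHom(F,\cO)$.

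\section{Canonical covering stacks}

Throughout this section, $X$ is a pair, and $r$ is a positive integer such that $rD_X$ is Cartier.

\subsection{Canonical covers}

The {\it canonical covering stack} of $X$ is
\[
\pi\colon\cX=\Bigl[\Spec_X\bigoplus_{j\in\Z}\cO_X(\lfloor jD_X\rfloor)\Big/\mathbb{G}_m\Bigr]\to X.
\]
Let $\Spec R\subseteq X$ be an open subset on which $rD_X=\operatorname{div}(\phi)$. Over it, $\cX$ is $[\Spec\wt R/\mu_r]$, where $\wt R$ is the normalization of $R$ in $\C(X)[t]/(t^r-\phi)$. In codimension one, this cover is ramified exactly along $B$, with index $m$ along a component of coefficient $1-1/m$. Hence $\wt R$ is Gorenstein with canonical singularities (see \cite[Section 2.3]{Kol13}, \cite[Proposition 5.20]{KM}). The dualizing sheaf $\omega$ of $\cX$ is a line bundle, and $\pi_*\omega^j=\cO_X(\lfloor jD_X\rfloor)$.

Coherent sheaves on $[\Spec\wt R/\mu_r]$ are $\mu_r$-equivariant $\wt R$-modules, and $\pi_*$ takes invariant parts. This gives the following facts.
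\begin{itemize}
\item[(C1)] The functor $\pi_*$ is exact, and vector bundles are projective objects over affine open subsets of $X$.
\item[(C2)] For a coherent sheaf $F$, the map $\bigoplus_j\omega^j\otimes\pi^*\pi_*(F\otimes\omega^{-j})\to F$ is surjective, where $j$ runs over any $r$ consecutive integers.
\item[(C3)] We have $\pi_*R\sHom(F,\omega)\cong R\sHom(\pi_*F,\omega_X)$.
\end{itemize}

\begin{dfn}
The pair $X$ is {\it cover terminal} (resp. {\it cover smooth}) if $\cX$ is terminal (resp. smooth).
\end{dfn}

\begin{lem}\label{numerator}
The pair $X$ is cover terminal if and only if no exceptional divisor $E$ over $X$ satisfies $a_X(E)=1/m$ for a positive integer $m$.
\begin{proof}
Let $F$ be a divisor over $\Spec\wt R$ lying above $E$, with ramification index $e$. By the Hurwitz formula, the log discrepancy of $F$ is $e\,a_X(E)$. The number $\ord_E(\phi)/r$ is the coefficient of $E$ in the pull-back of $D_X$, so it is congruent to $-a_X(E)$ modulo $\Z$. Hence $e$ is the denominator of $a_X(E)$, and the log discrepancy of $F$ is its numerator. Finally, $F$ is exceptional if and only if $E$ is exceptional.
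\end{proof}
\end{lem}

Assume that $X$ is of quotient type; in particular, it is $\Q$-factorial. \'Etale locally near a given point, $\wt X=[U/G]$, where $U$ is smooth and affine and $G$ fixes a point $u\in U$. Let $H\subseteq G$ be the kernel of the determinant of the action on $T_uU$. After shrinking $U$, the sheaf $\omega_U$ has a semi-invariant generator. Then $U/H\to U/G$ is the canonical cover, and the natural morphism $\wt X\to\cX$ is
\begin{equation}\label{local}
[U/G]\to[(U/H)/(G/H)].
\end{equation}
Since $H$ contains no reflection, $X$ is cover smooth if and only if all the groups $H$ are trivial. In that case $\wt X=\cX$. Conversely, every cover smooth pair is of quotient type.

\begin{ex}
Let $X=\C^3/\frac1n(1,1,1)$. If $3\nmid n$, then $X$ is cover smooth. If $n=3m$, the exceptional divisor of the blow-up has log discrepancy $1/m$, and $X$ is not cover terminal.
\end{ex}

\begin{lem}\label{negativity}
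Let $X$ and $Y$ be birational pairs with $D_Y$ nef over $S$. If $a_X(E)\leq a_Y(E)$ for every prime divisor $E$ on $X$, then $X\geq_KY$.
\begin{proof}
On a common resolution, put $F=p^*D_X-q^*D_Y$. Then $-F$ is $p$-nef and $p_*F\geq0$. Hence $F\geq0$ by \cite[Lemma 3.39]{KM}.
\end{proof}
\end{lem}

\subsection{Descent of integral functors}

Let $\cX_1$ and $\cX_2$ be smooth Deligne--Mumford stacks that are proper over a separated Deligne--Mumford stack $\cS$. We assume that every coherent sheaf on $\cX_i$ is a quotient of a vector bundle, as is the case for orbifolds with quasi-projective coarse spaces. Let $\cW\to\cX_1\times_{\cS}\cX_2$ be a finite morphism with projections $p_1$ and $p_2$, and put
\[
\Phi=Rp_{1*}Lp_2^*\colon\Db(\cX_2)\to\Db(\cX_1).
\]
For an \'etale morphism $V\to\cS$ from an affine scheme, let $\Phi_V$ be the functor obtained by base change.

\begin{lem}\label{descent}
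If $\Phi_V$ is fully faithful (resp. an equivalence) for all $V$ in a covering of $\cS$, then so is $\Phi$. Conversely, if $\Phi$ is fully faithful, then so is every $\Phi_V$.
\begin{proof}
By Grothendieck duality \cite{Nir}, $\Phi$ has the right adjoint $Rp_{2*}p_1^!$. Both functors preserve $\Db$ since the $\cX_i$ are smooth, and both commute with \'etale base change on $\cS$. Therefore the invertibility of the unit and of the counit can be checked on a covering. For the converse, the unit for $\Phi_V$ is invertible on pull-backs of vector bundles on $\cX_2$. These split generate $\Db(\cX_2\times_{\cS}V)$, because $V\to\cS$ is affine.
\end{proof}
\end{lem}

\section{$K$-equivalent orbifolds}

In this section, we prove Theorem \ref{intro 1}.

\subsection{Reduction to cover smooth pairs}

We use the following theorem \cite[Theorem 1.2]{BKR}. Let a finite group $H$ act faithfully on a smooth quasi-projective threefold $U$ so that $\omega_U$ is locally trivial as an $H$-sheaf. Then the main component of the $H$-Hilbert scheme is a crepant resolution of $U/H$, and the universal cluster induces an equivalence from its derived category to $\Db([U/H])$.

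\begin{prop}\label{hilb}
Let $X$ be a pair of quotient type. There is a cover smooth pair $X'$ with a crepant projective birational morphism $X'\to X$ such that $\Db(\cX')\cong\Db(\wt X)$.
\begin{proof}
By \eqref{local}, the stack $\cX$ is covered by \'etale charts $V=U/H$ with $\wt X\times_{\cX}V=[U/H]$. The main component of the $H$-Hilbert scheme depends only on the stack $[U/H]$: it is the closure of the free locus in the Quot space of the structure sheaf \cite{OS}. Its formation commutes with \'etale base change on $V$. Hence these schemes descend to a representable proper morphism $\cH\to\cX$, and the universal clusters descend to a closed substack $\cW\subseteq\wt X\times_{\cX}\cH$. The stack $\cH$ is smooth and crepant over $\cX$, and $\Db(\cH)\cong\Db(\wt X)$ by Lemma \ref{descent}.

Let $X'$ be the coarse space of $\cH$, with the ramification divisor as its boundary. For large $n$, the bundle $F=\bigoplus_{i\leq n}T_{\wt X}^{\otimes i}$ contains every irreducible representation of every stabilizer. On each chart, the line bundle $\det(p_{2*}p_1^*F)$ is a product of positive powers of the determinants of all tautological bundles, so it is ample over $\cX$. A power of it descends to $X'$, and so $X'\to X$ is projective.

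The stabilizers of $\cH$ inject into those of $\cX$, and $\omega_{\cH}$ is the pull-back of $\omega$. Thus they act faithfully on $\omega_{\cH}$. Hence $X'$ is cover smooth and $\cX'=\cH$.
\end{proof}
\end{prop}

\subsection{Equivariant flops}

By a {\it log flop}, we mean a diagram $X\xrightarrow{f}Z\xleftarrow{g}X^+$ of small crepant projective birational morphisms of pairs, where $X$ and $X^+$ are $\Q$-factorial and some $f$-anti-ample divisor has $g$-ample strict transform. The following adapts the argument of \cite[Theorem 4.6]{Kaw02b}.

\begin{prop}\label{connect}
Two $K$-equivalent $\Q$-factorial cover terminal pairs $X$ and $Y$ are connected by a finite sequence of log flops between cover terminal pairs.
\begin{proof}
A prime divisor on $Y$ has log discrepancy of the form $1/m$, so it is not exceptional over $X$ by Lemma \ref{numerator}. By symmetry, $X\dashrightarrow Y$ is an isomorphism in codimension one, and it identifies the boundaries.

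Let $H$ be a general very ample divisor on $Y$, and let $H_X$ be its strict transform. Fix a rational number $\varepsilon>0$ such that $(X,B+\varepsilon H_X)$ is klt. If $H_X$ is nef over $S$, the negativity lemma shows that $H_X$ and $H$ have the same pull-back to a common resolution. Then $X\to Y$ is a small morphism, and it is an isomorphism since $Y$ is $\Q$-factorial.

Suppose that $H_X$ is not nef. Let $\Gamma\subset X$ be a curve contracted over $S$ with $H_X\cdot\Gamma<0$. It lies in the indeterminacy locus of $X\dashrightarrow Y$, so there are only finitely many such curves. By Zariski's main theorem, the graph in $X\times_SY$ contains a surface mapping onto $\Gamma$. This surface does not map onto a divisor of $Y$, so it equals $\Gamma\times\Gamma'$ for a curve $\Gamma'\subset Y$. The pull-backs of $D_X$ and $D_Y$ have the same degree on $\Gamma\times\{y\}$. Hence $D_X\cdot\Gamma=0$.

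The cone $\overline{NE}(X/S)$ is the sum of its $H_X$-nonnegative part and the rays spanned by these finitely many curves. Thus one of them spans an extremal ray, which is $D_X$-trivial and $(D_X+\varepsilon H_X)$-negative. Its contraction $f\colon X\to Z$ is small, and $D_X=f^*D_Z$ by \cite[Theorem 3.25]{KM}. The $(D_X+\varepsilon H_X)$-flip $X^+$ is therefore a log flop. It has the same prime divisors and the same log discrepancies as $X$, so it is cover terminal. We repeat this with the same $\varepsilon$, and the process stops by the termination of log flips.
\end{proof}
\end{prop}

Recall that the flop of a small crepant projective contraction of a smooth threefold is smooth \cite[Theorem 2.4]{Kol89}, and that the structure sheaf of the fibre product induces a derived equivalence \cite{Bri, Che, BB}. The contraction is not required to be extremal.

\begin{prop}\label{flop}
Let $X\to Z\leftarrow X^+$ be a log flop. If $X$ is cover smooth, then so is $X^+$, and $\Db(\cX^+)\cong\Db(\cX)$.
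\begin{proof}
Let $\cZ$ be the canonical covering stack of $Z$. Since both morphisms are crepant, the canonical covers of $X$ and $X^+$ are locally obtained by taking the same root of the same function as for $Z$. Hence there are representable, projective, small and crepant morphisms $\cX\to\cZ\leftarrow\cX^+$. Over an affine \'etale chart of $\cZ$, this diagram is a flop of a smooth threefold. Thus $\cX^+$ is smooth, and Lemma \ref{descent} applies to $\cW=\cX\times_{\cZ}\cX^+$.
\end{proof}
\end{prop}

The following proves Conjecture \ref{conj}\,(1) in dimension three.

\begin{thm}\label{main 1}
If $X$ and $Y$ are $K$-equivalent pairs of quotient type, then $\Db(\wt X)\cong\Db(\wt Y)$.
\begin{proof}
By Proposition \ref{hilb}, we may assume that both pairs are cover smooth. They are connected by log flops by Proposition \ref{connect}, and Proposition \ref{flop} applies to each of these in turn.
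\end{proof}
\end{thm}

\section{Equivariant modifying sheaves}

Throughout this section, $X$ is a $\Q$-factorial cover terminal pair. Then $\cX$ is Gorenstein with isolated singularities, so a reflexive sheaf on $\cX$ is locally free outside a finite set. For a projective birational morphism $f\colon X\to Z$ to a normal quasi-projective variety, we put $h=f\circ\pi$ and fix an ample line bundle $A$ on $Z$.

\subsection{Modifying generators}

\begin{dfn}\label{dfn mg}
A maximal Cohen--Macaulay sheaf $N$ on $\cX$ is a {\it modifying generator} if the algebra $\cA_N=\pi_*\sEnd(N)$ is Cohen--Macaulay and, locally on $X$, we have $\omega^j\in\add N$ for all $j$.
\end{dfn}

For example, $\cG=\bigoplus_{j=0}^{r-1}\omega^j$ is a modifying generator. If a modifying generator $N$ is a vector bundle, it is locally a progenerator by (C1) and (C2). Hence $\pi_*\sHom(N,-)$ identifies coherent sheaves on $\cX$ with coherent $\cA_N$-modules (cf. \cite[Proposition 3.12]{Hir}). In particular,
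\begin{equation}\label{morita}
\Perf\cA_{\cG}\cong\Perf\cX,\qquad\text{and}\qquad\Perf\cA_N\cong\Db(\cX)\ \text{ for every $N$ if $\cX$ is smooth.}
\end{equation}

The following is an equivariant form of \cite[Lemma 2.7]{IW}.

\begin{lem}\label{rigid}
Let $N$ be a maximal Cohen--Macaulay sheaf on $\cX$. Then $\cA_N$ is Cohen--Macaulay if and only if $\pi_*\sExt^1(N,N)=0$.
\begin{proof}
Let $x\in X$ be a closed point. On the local canonical cover, the complex $R\Gamma_xR\Hom(N,N)\cong R\Hom(N,R\Gamma_xN)$ is concentrated in degrees at least three, and the modules $\Ext^i(N,N)$ have finite length for $i>0$. The local cohomology spectral sequence gives an equivariant isomorphism $\Ext^1(N,N)\cong H^2_x(\Hom(N,N))$. Since $\cA_N$ is reflexive, the result follows by taking invariant parts.
\end{proof}
\end{lem}

\begin{lem}\label{tilting}
Let $\cA$ be a coherent algebra on $X$, and let $P$ be a coherent $\cA$-module that is perfect. Assume that $Rf_*R\sHom_{\cA}(P,P)$ is a sheaf of algebras $\Lambda$ in degree zero. Then
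\[
\Phi=f^{-1}(-)\otimes^L_{f^{-1}\Lambda}P\colon\Perf\Lambda\to\Perf\cA
\]
is fully faithful. It is an equivalence if $P$ split generates $\Perf\cA$ locally over $Z$.
\begin{proof}
On unbounded derived categories, $\Phi$ has the right adjoint $\Psi=Rf_*R\sHom_{\cA}(P,-)$. Both functors commute with restriction to open subsets of $Z$. The unit is invertible on $\Lambda$, hence on every perfect complex. Under the last assumption, let $G\in\Perf\cA$. Then $\Psi G$ is perfect and $\Phi\Psi G\to G$ is invertible, since these properties are local on $Z$ and hold for $G=P$.
\end{proof}
\end{lem}

\subsection{Pushing forward along small contractions}

\begin{prop}\label{push}
Assume that $f\colon X\to Z$ is small, and that one of the following holds:
\begin{itemize}
\item[(a)] $D_X$ is $f$-ample and $Z$ has rational singularities.
\item[(b)] For some $r>0$, the divisor $rD_X$ is the pull-back of a Cartier divisor on $Z$.
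\end{itemize}
Let $N$ be a modifying generator. Then there is a reflexive sheaf $T$ on $\cX$ such that $\Lambda=h_*\sEnd(T)$ is Cohen--Macaulay and $\Perf\Lambda\cong\Perf\cA_N$.
\begin{proof}
The fibres of $f$ have dimension at most one, so $R^2h_*=0$. We first show that
\begin{equation}\label{kv}
R^1h_*\omega^j=0\quad\text{for all }j\geq0.
\end{equation}
For $j\geq1$, we have $\lfloor jD_X\rfloor=K_X+(B-\{jB\})+(j-1)D_X$. By the form of the coefficients, $0\leq B-\{jB\}\leq B$. Thus Kawamata--Viehweg vanishing applies \cite[Theorem 1-2-5, Remark 1-2-6]{KMM}. The case $j=0$ follows from rationality in (a), and from the case $j=r$ in (b).

Let $\cT$ be the class of coherent sheaves $G$ with $R^1h_*(G\otimes\omega^j)=0$ for all $j\geq0$. It is stable under tensoring with $\omega$. Let $L$ be a very ample line bundle on $X$, and put
\[
F=\bigoplus_{i=0}^3N\otimes\pi^*L^{-a-i}.
\]
By (C2), we can choose $a$ so large that $F^*$ is a quotient of a sum of copies of $\omega^j$ with $0\leq j<r$. The map $F^*\otimes G\to\sHom(F,G)$ is surjective outside a finite set. Therefore
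\begin{equation}\label{ext proj}
R^1h_*\sHom(F,G)=0\quad\text{for all }G\in\cT.
\end{equation}

Next, we modify sheaves so that they belong to $\cT$. Let $G$ be a coherent sheaf and $j\geq0$. The sheaf $R^1h_*(G\otimes\omega^j)$ has finite support, which lies in an affine open set $\{s\neq0\}$ for a section $s$ of a power of $A$. After multiplication by a power of $s$, its generators lift to classes in $H^1(\cX,G\otimes\omega^j\otimes h^*A^k)$ for some $k$. These classes define an extension
\[
0\to G\to G'\to(\omega^{-j}\otimes h^*A^{-k})^{\oplus n}\to0.
\]
By \eqref{kv}, we have $R^1h_*(G'\otimes\omega^j)=0$, and $R^1h_*(G'\otimes\omega^i)$ is a quotient of $R^1h_*(G\otimes\omega^i)$ for $i>j$. We call this operation {\it step $j$}.

In case (a), choose $m$ such that $R^1h_*(F\otimes\omega^j)=0$ for all $j>m$. In case (b), put $m=r-1$. Applying the steps $m,m-1,\dots,0$ to $F$, we obtain $T'\in\cT$. For $0\leq i\leq m$, applying the steps $i-1,\dots,0$ to $\omega^{-i}$, we obtain $T_i\in\cT$ by \eqref{kv}. Set
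\[
T=T'\oplus T_0\oplus\dots\oplus T_m.
\]
This sheaf has a filtration whose quotients are $F$ and line bundles $\omega^{-j}\otimes h^*A^k$ with $j\geq0$. By (C1), the filtration splits locally on $X$. Hence $T\in\add N$ locally on $X$. Moreover, \eqref{ext proj} gives $R^1h_*\sHom(T,G)=0$ for all $G\in\cT$. In particular,
\begin{equation}\label{two vanishings}
R^1h_*\sEnd(T)=0\quad\text{and}\quad R^1h_*\sHom(T,T\otimes\omega)=0.
\end{equation}

The sheaf $\pi_*\sEnd(T)$ is Cohen--Macaulay, and its canonical dual is $\pi_*\sHom(T,T\otimes\omega)$ by (C3). By \eqref{two vanishings} and Grothendieck duality, $R\sHom(\Lambda,\omega_Z^\bullet)$ is concentrated in a single degree. Thus $\Lambda$ is Cohen--Macaulay.

The $\cA_N$-module $P=\pi_*\sHom(N,T)$ is locally projective, and $Rf_*R\sHom(P,P)=\Lambda$. Restrict to an affine open subset of $Z$ on which $A$ is trivial. By induction on $i$, the thick subcategory generated by $P$ contains $\pi_*\sHom(N,\omega^{-i})$ for $0\leq i\leq m$. Hence it contains $\pi_*\sHom(N,F)=\bigoplus_{i=0}^3\cA_N\otimes L^{-a-i}$. The Koszul complex of four sections of $L$ without common zero shows that it contains $\cA_N\otimes L^k$ for every $k$. These objects are compact generators of the derived category of quasi-coherent $\cA_N$-modules, so they split generate $\Perf\cA_N$ by \cite{Nee}. Now Lemma \ref{tilting} gives the equivalence.
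\end{proof}
\end{prop}

\subsection{Two-term resolutions}

For a point $z\in Z$, put $\cX_z=\cX\times_Z\Spec\cO_{Z,z}$, and denote by $\Ext^i_z$ the Ext groups on $\cX_z$ with supports in $h^{-1}(z)$. We consider the following condition on a reflexive sheaf $M$:
\begin{equation}\label{star}
\Ext^i_z(M,M\otimes\omega^k)=0\quad\text{for $i,k\in\{0,1\}$ and all $z$ of codimension at least two.}
\end{equation}
This vanishing is automatic if $h^{-1}(z)$ has codimension at least two, since $M\otimes\omega^k$ is reflexive. In particular, \eqref{star} always holds when $f$ is small.

The following is our substitute for \cite[Lemma 6.9]{Hir}. We do not start from a maximal modifying module. Instead, we produce the modifying generator as a syzygy of $M$.

\begin{prop}\label{pull}
Let $M$ be a reflexive sheaf on $\cX$ satisfying \eqref{star}, and assume that $\Lambda=h_*\sEnd(M)$ is Cohen--Macaulay. Then there are a modifying generator $N$ and a fully faithful functor $\Perf\Lambda\to\Perf\cA_N$.
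\begin{proof}
Put $\cC=M^\vee\otimes^LM$. Since $\cX$ is Gorenstein, $R\sHom(\cC,\omega)\cong R\sHom(M,M\otimes\omega)$. Let $z\in Z$ be a point of codimension $c$. By (C3), Grothendieck duality and local duality, the Matlis dual of $(R^ih_*\cC)_z$ is $\Ext^{c-i}_z(M,M\otimes\omega)$. Hence \eqref{star} gives
\begin{equation}\label{top}
(R^{c-1}h_*\cC)_z=0\quad\text{for }c=2,3.
\end{equation}

Over the non-closed points of $Z$, the sheaf $M$ is locally free and the fibres have dimension at most one. By \eqref{top} for $c=2$, the complex $Rh_*R\sHom(M,M)$ equals $\Lambda$ at all these points. Let $z$ be a closed point with punctured spectrum $U_z$. By \eqref{star}, restriction to $h^{-1}(U_z)$ gives an injection
\[
\Ext^1_{\cX_z}(M,M)\hookrightarrow H^1(U_z,\Lambda)=H^2_z(\Lambda)=0.
\]
Therefore
\begin{equation}\label{ext1}
R^1h_*R\sHom(M,M)=0.
\end{equation}

Choose an exact sequence $0\to K\to V\to M\to0$ with $V$ a vector bundle. By the depth lemma, $K$ is maximal Cohen--Macaulay, so $K^\vee=K^*$. Consider the complex
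\[
\cD=[\sHom(V,M)\to\sHom(K,M)]
\]
in degrees $0$ and $1$, which is the truncation $\tau_{\leq1}R\sHom(M,M)$. Then $R^0h_*\cD=\Lambda$, and $R^1h_*\cD=0$ by \eqref{ext1}. Since $\cH^1(\cD)$ has finite support and the fibres have dimension at most two, we also have $R^ih_*\cD=0$ for $i\geq3$.

Let $\cQ$ be the cone of the natural map $K^*\otimes^LM\to\sHom(K,M)$. Its cohomology sheaves have finite support and lie in degrees at most zero. The map $\sHom(K,V)=K^*\otimes V\to K^*\otimes M$ is surjective, and $\sExt^1(K,V)=0$. Hence
\[
\cH^0(\cQ)=\operatorname{Cok}\bigl(\sHom(K,V)\to\sHom(K,M)\bigr)=\sExt^1(K,K).
\]
The cone of $V^*\otimes M\to K^*\otimes^LM$ is $\cC[1]$. Thus the octahedral axiom gives a triangle $\cC\to\cD\to\cQ[-1]$, and so an exact sequence
\[
0=R^1h_*\cD\to h_*\sExt^1(K,K)\to R^2h_*\cC\to R^2h_*\cD\to0.
\]
The sheaf $R^2h_*\cC$ vanishes by \eqref{top} for $c=3$. Since $\sExt^1(K,K)$ has finite support, we conclude that
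\[
\pi_*\sExt^1(K,K)=0\quad\text{and}\quad Rh_*\cD=\Lambda.
\]

Set $N=K\oplus V\oplus\cG$. Then $\pi_*\sExt^1(N,N)=0$, and $N$ is a modifying generator by Lemma \ref{rigid}. For $P=\pi_*\sHom(N,M)$, the sequence
\[
0\to\pi_*\sHom(N,K)\to\pi_*\sHom(N,V)\to P\to0
\]
is exact, and its first two terms are direct summands of $\cA_N$. Hence $P$ is perfect, and $R\sHom_{\cA_N}(P,P)=\pi_*\cD$. The result follows from Lemma \ref{tilting}.
\end{proof}
\end{prop}

\subsection{Extension across an exceptional divisor}

Assume that $f\colon X\to Z$ is the divisorial contraction of a $D_X$-negative extremal ray. Let $E$ be its exceptional divisor, and let $\cE\subset\cX$ be the reduced preimage of $E$. A $\Q$-Cartier Weil divisor on a Gorenstein terminal threefold is Cartier \cite[Lemma 5.1]{Kaw88}, so $\cE$ is a Cartier divisor. We choose $r$ such that $\cO(-r\cE)$ and $\omega^{-r}$ are pull-backs of $f$-very ample line bundles on $X$.

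\begin{prop}\label{lattice}
Let $M^\circ$ be a reflexive sheaf on $\cX\setminus\cE$. It has a reflexive extension $M$ to $\cX$ that satisfies \eqref{star} and such that, locally over $Z$, every endomorphism of $M^\circ$ extends to $M$.
\begin{proof}
Let $\iota\colon\cX\setminus\cE\to\cX$ be the inclusion. By a {\it lattice}, we mean a coherent reflexive subsheaf $M\subset\iota_*M^\circ$ that restricts to $M^\circ$. Then $M|_{\cE}$ is pure of dimension two. The local cohomology sheaf $\cH^1_{\cE}(M)=\iota_*M^\circ/M$ has an exhaustive filtration with quotients $M(n\cE)|_{\cE}$ for $n\geq1$.

We define two classes of coherent sheaves on $\cE$. Let $\cF$ consist of the sheaves $G$ without nonzero subsheaves of dimension at most one such that
\[
h_*(G(a\cE)\otimes\omega^b)=0\quad\text{for all }a,b\geq0.
\]
Let $\cP$ consist of the sheaves $G'$ such that $h_*\sHom(G',G)=0$ for all $G\in\cF$. The class $\cF$ is stable under tensoring with $\cO(\cE)$ and $\omega$. The class $\cP$ is closed under quotients and extensions. It contains all sheaves of dimension at most one, and all line bundles
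\begin{equation}\label{positive}
\cO_{\cE}(-a\cE)\otimes\omega^{-b}\otimes h^*A^k\qquad(a,b\geq0,\ k\in\Z).
\end{equation}
The filtration above shows that, for lattices $M$ and $M'$ and for $k\geq0$,
\begin{equation}\label{orth}
M|_{\cE}\in\cP,\ \ M'(\cE)|_{\cE}\in\cF\quad\Longrightarrow\quad h_*\sHom\bigl(M,\cH^1_{\cE}(M'\otimes\omega^k)\bigr)=0.
\end{equation}

Fix a lattice $M_0$, and let $n$ be a large multiple of $r$. By (C2) and relative ampleness, $M_0(-n\cE)|_{\cE}$ is a quotient of a sum of line bundles \eqref{positive}, so it belongs to $\cP$. We claim that $G=M_0(n\cE)|_{\cE}$ belongs to $\cF$. The generic fibre of $E\to f(E)$ has positive dimension, and a sufficiently negative twist of a torsion-free sheaf on it has no sections. Hence $h_*(G(a\cE)\otimes\omega^b)=0$ for $0\leq a,b<r$. Locally over $Z$, multiplication by sections of $\cO(-r\cE)$ and $\omega^{-r}$ that are nonzero on $\cE$ reduces arbitrary $a,b\geq0$ to this range. This proves the claim.

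By \eqref{orth}, every lattice $M$ with $M|_{\cE}\in\cP$ is contained in $M_0((n-1)\cE)$. Since such lattices exist, there is a maximal one, which we denote by $M$. We show that $M(\cE)|_{\cE}\in\cF$. Otherwise, there is a nonzero map to $M(\cE)|_{\cE}$ from a line bundle \eqref{positive}. The saturation $G'$ of its image belongs to $\cP$. Let $M_1\subseteq M(\cE)$ be the preimage of $G'$. The quotient $M(\cE)/M_1$ has no nonzero subsheaf of dimension at most one, so $M_1$ is a lattice, and it strictly contains $M$. In the exact sequence
\[
0\to M/M_1(-\cE)\to M_1|_{\cE}\to G'\to0,
\]
the first term is a quotient of $M|_{\cE}$. Hence $M_1|_{\cE}\in\cP$, which contradicts maximality.

We can now apply \eqref{orth} with $M'=M$. The case $k=0$ gives the assertion on endomorphisms. Since $R\underline{\Gamma}_{\cE}(M\otimes\omega^k)=\cH^1_{\cE}(M\otimes\omega^k)[-1]$, it also shows that $Rh_*R\sHom(M,R\underline{\Gamma}_{\cE}(M\otimes\omega^k))$ is concentrated in degrees at least two for $k=0,1$. Taking local cohomology at $z\in f(E)$ gives \eqref{star} at $z$. At the other points, \eqref{star} is automatic.
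\end{proof}
\end{prop}

\subsection{Steps of the log minimal model program}

The following proves Theorem \ref{intro 3}.

\begin{thm}\label{step}
Let $X\dashrightarrow Y$ be a log divisorial contraction, a log flip or a log flop between $\Q$-factorial cover terminal pairs. For every modifying generator $N'$ on $\cY$, there are a modifying generator $N$ on $\cX$ and a fully faithful functor $\Perf\cA_{N'}\to\Perf\cA_N$.
\begin{proof}
Suppose that $f\colon X\to Y$ is a divisorial contraction. The stacks $\cX$ and $\cY$ agree over $Y\setminus f(E)$. Apply Proposition \ref{lattice} to the restriction of $N'$, and let $M$ be the resulting sheaf. Since $\cA_{N'}$ is reflexive and $f(E)$ has codimension at least two, we have $h_*\sEnd(M)=\cA_{N'}$. Thus Proposition \ref{pull} applies.

Suppose that $X\xrightarrow{f}Z\leftarrow Y$ is a log flip or a log flop. In the first case, $R^if_*\cO_X=0$ for $i>0$ by Kawamata--Viehweg vanishing, so $Z$ has rational singularities. In both cases, Proposition \ref{push} applies to $Y\to Z$. It gives a reflexive sheaf $T$ on $\cY$ and a Cohen--Macaulay algebra $\Lambda$ on $Z$ with $\Perf\cA_{N'}\cong\Perf\Lambda$. The stacks $\cX$ and $\cY$ are isomorphic in codimension one. Let $M$ be the reflexive sheaf on $\cX$ corresponding to $T$. Then $h_*\sEnd(M)=\Lambda$, and \eqref{star} holds since $f$ is small. Again, Proposition \ref{pull} applies.
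\end{proof}
\end{thm}

\section{Minimal orbifolds and the McKay correspondence}

In this section, we prove Theorem \ref{intro 2} and its corollaries. To use Theorem \ref{step}, we need a log minimal model program in which every pair is cover terminal. We obtain it by first modifying the larger orbifold.

\subsection{Extraction of divisors}

We use the following cases of \cite[Theorem 4.2]{Kaw05}. Let $(X,B)$ and $(X',B')$ be simplicial toric pairs with coefficients of the form $1-1/m$, and assume that $X\geq_KX'$. Suppose that either $X'=X$, or $X'\to X$ is a toric divisorial contraction under which $B'$ pushes forward to $B$. Then the normalization of $\wt X\times_X\wt X'$ induces a fully faithful functor $\Db(\wt X')\to\Db(\wt X)$.

\begin{prop}\label{extract}
Let $X$ be a cover smooth pair. Let $E$ be a divisor over $X$, not necessarily exceptional, and let $m$ be a positive integer with $a_X(E)<1/m$. Then there is a pair $X'$ of quotient type, with a projective birational morphism $X'\to X$, such that the following hold.
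\begin{itemize}
\item[$(1)$] The prime divisors on $X'$ are those on $X$ together with $E$. We have $a_{X'}(E)=1/m$, and the other coefficients are unchanged.
\item[$(2)$] $X\geq_KX'$, and there is a fully faithful functor $\Db(\wt X')\to\Db(\cX)$.
\end{itemize}
\begin{proof}
Put $a=a_X(E)$, and let $x$ be a closed point of the centre of $E$. The henselization of $\cX$ over $x$ is that of $[\mathbb{A}^3/G]$ over the origin, where $G\subset\mathrm{GL}_3(\C)$ is a finite group on which $\det$ is injective. Thus $G$ is cyclic, and we may assume that it is diagonal in the coordinates $x_1,x_2,x_3$.

Let $E'$ be a divisor over the henselization that lies above $E$. Extend $\ord_{E'}$ to a rational valued valuation on the $G$-cover, and let $w_i\geq0$ be its value on $x_i$. The form $\Omega=dx_1\wedge dx_2\wedge dx_3/x_1x_2x_3$ is $G$-invariant, and
\[
a=(1+\ord_{E'}\Omega)+w_1+w_2+w_3.
\]
The first summand is the log discrepancy of $E'$ with respect to the reduced toric boundary, so it is a nonnegative integer. Since $a<1$, it is zero. Hence $E'$ is a log canonical place of the toric boundary, that is, a toric divisor. Its primitive vector is $w=(w_1,w_2,w_3)$, and $w_1+w_2+w_3=a$. The diagonal matrix with entries $\exp(2\pi\sqrt{-1}\,w_i)$ is an element of $G$ with determinant $\exp(2\pi\sqrt{-1}\,a)$, so it is determined by $a$. Since $0\leq w_i<1$, the vector $w$ is also determined by $a$. Therefore exactly one divisor $E'$ lies above $E$.

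Put $X'=\Proj_X\bigoplus_{k\geq0}\mathfrak{a}_k$, where $\mathfrak{a}_k$ is the ideal of functions with $\ord_E\geq k$. By the previous paragraph, $X'\to X$ is \'etale locally the star subdivision along $w$. It is an isomorphism if $E$ lies on $X$. Define the boundary of $X'$ by (1). The resulting pair is locally simplicial toric, so it is of quotient type. The pull-back of $D_X$ is $D_{X'}+(1/m-a)E$, and hence $X\geq_KX'$. The normalization of $\cX\times_X\wt X'$ induces a fully faithful functor by the toric theorem above and both parts of Lemma \ref{descent}.
\end{proof}
\end{prop}

\begin{lem}\label{prepare}
Let $X$ be a pair of quotient type, and let $Y$ be a pair such that $D_Y$ is nef over $S$ and $X\geq_KY$. Then there is a cover smooth pair $X_0\geq_KY$, with a fully faithful functor $\Db(\cX_0)\to\Db(\wt X)$, such that
\begin{equation}\label{gap}
\text{there are no $E$ and $m\in\Z_{>0}$ with }\ a_{X_0}(E)<1/m\leq a_Y(E).
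\end{equation}
\begin{proof}
Let $\nu(X)$ be the number of couples $(E,m)$ with $a_X(E)<1/m\leq a_Y(E)$. It is finite, because a klt pair has only finitely many divisors with log discrepancy less than one \cite[Proposition 2.36]{KM}. We argue by induction on $\nu(X)$. By Proposition \ref{hilb}, we may assume that $X$ is cover smooth; this does not change the log discrepancies. If $\nu(X)=0$, we are done. Otherwise, apply Proposition \ref{extract} to one such couple $(E,m)$. The resulting pair satisfies $a_{X'}\leq a_Y$ on every prime divisor of $X'$, so $X'\geq_KY$ by Lemma \ref{negativity}. Since $a_{X'}\geq a_X$ and $a_{X'}(E)=1/m$, we have $\nu(X')<\nu(X)$.
\end{proof}
\end{lem}

\subsection{Embeddings of minimal models}

The following proves Theorem \ref{intro 2}, and hence Conjecture \ref{conj}\,(2) in dimension three for relatively minimal pairs $(Y,C)$.

\begin{thm}\label{main 2}
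Let $X$ be a pair of quotient type, and let $Y$ be a pair such that $D_Y$ is nef over $S$ and $X\geq_KY$.
\begin{itemize}
\item[$(1)$] If $Y$ is of quotient type, there is a fully faithful functor $\Db(\wt Y)\to\Db(\wt X)$.
\item[$(2)$] If $Y$ is $\Q$-factorial and cover terminal, there is a fully faithful functor $\Perf\cY\to\Db(\wt X)$.
\end{itemize}
\begin{proof}
By Proposition \ref{hilb} applied to $Y$, it suffices to prove (2). Take $X_0$ as in Lemma \ref{prepare}, and run a log minimal model program
\[
X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_n
\]
over $S$. The functions $a_{X_i}$ and $a_{X_0}$ agree on the prime divisors of $X_i$. By Lemma \ref{negativity}, we obtain
\begin{equation}\label{sandwich}
a_{X_0}\leq a_{X_i}\leq a_Y.
\end{equation}
In particular, the pull-back of $D_{X_n}$ to a common resolution with $Y$ is the sum of a relatively nef divisor and an effective divisor. Thus the program does not end with a Mori fibre space, and $D_{X_n}$ is nef over $S$.

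We claim that every $X_i$ is cover terminal. Suppose that $E$ is exceptional over $X_i$ and $a_{X_i}(E)=1/m$. By \eqref{gap} and \eqref{sandwich}, we have $a_{X_0}(E)=1/m$. Since $X_0$ is cover smooth, $E$ lies on $X_0$ by Lemma \ref{numerator}. Hence $E$ is contracted at some step before $X_i$, and its log discrepancy strictly increases at that step. This is a contradiction, so the claim follows from Lemma \ref{numerator}.

Let $E$ be a prime divisor on $Y$. Then $a_Y(E)=1/m$ for some $m$, so $a_{X_n}(E)=a_Y(E)$ by \eqref{gap} and \eqref{sandwich}. Since $D_{X_n}$ is nef over $S$, Lemma \ref{negativity} gives $Y\geq_KX_n$. Therefore $X_n$ and $Y$ are $K$-equivalent, and they are connected by log flops by Proposition \ref{connect}.

We have connected $X_0$ to $Y$ by a sequence of maps to which Theorem \ref{step} applies. Start with the modifying generator $\cG$ on $\cY$, and go backwards along this sequence. We obtain a modifying generator $N$ on $\cX_0$ and a fully faithful functor $\Perf\cA_{\cG}\to\Perf\cA_N$. Since $\cX_0$ is smooth, \eqref{morita} identifies it with a functor $\Perf\cY\to\Db(\cX_0)$. We compose it with the functor of Lemma \ref{prepare}.
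\end{proof}
\end{thm}

\subsection{The McKay correspondence}

\begin{proof}[Proof of Corollary \ref{intro cor 1}]
Take $S=X=\C^3/G$. Then (1) is a special case of Theorem \ref{main 1}. In (2), the pair $(Y,0)$ is cover terminal by Lemma \ref{numerator}. Every prime divisor $E$ on $X$ satisfies $a_X(E)\leq1=a_Y(E)$, so $X\geq_KY$ by Lemma \ref{negativity}. Now apply Theorem \ref{main 2}\,(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro cor 2}]
Take $S=Y$, so that $K_Y$ is nef over $S$. Since $Y$ is canonical, we have $(X,0)\geq_K(Y,0)$, and Theorem \ref{main 2}\,(1) gives the embedding. In the crepant case, Theorem \ref{main 1} gives an equivalence.
\end{proof}

\end{document}
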